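\documentclass{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{C}P}
\def\CPb{\overline{\mathbb{C}P}{}^2}
\def\bdy{\partial}
\def\s{\mathfrak{s}}
\def\dfn#1{{\em #1}}
\DeclareMathOperator{\Int}{int}

\title{The $4$-manifolds that admit achiral Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every smooth, closed, oriented 4-manifold with indefinite intersection form admits an achiral Lefschetz fibration over $S^2$, and we list the remaining 4-manifolds that do. We also determine, in terms of the genera of embedded surfaces, when a 4-manifold has an achiral Lefschetz pencil with a given positive number of negative critical points. In particular, every indefinite 4-manifold with $b_2\geq 3$ has such a pencil with at most two negative critical points.
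\end{abstract}
\maketitle

\section{Introduction}
By theorems of Donaldson \cite{Donaldson} and Gompf \cite{GS}, a closed 4-manifold has a Lefschetz pencil exactly when it is symplectic. In an \dfn{achiral} Lefschetz fibration or pencil the critical points may have either orientation. Many non-symplectic manifolds then occur, beginning with Matsumoto's fibration of $S^4$ by tori \cite{Matsumoto82}. The purpose of this paper is to say which ones.

Harer \cite{Harer} showed that every 4-dimensional 2-handlebody is an achiral Lefschetz fibration over the disk. For closed manifolds, Etnyre and Fuller \cite{EF} proved that every $X$ admits an achiral Lefschetz fibration over $S^2$ after surgery on a suitable circle. When $X$ is simply connected this gives fibrations on $X\#S^2\times S^2$ and $X\# S^2\widetilde\times S^2$. Later work avoided the surgery by allowing circles of fold singularities. Gay and Kirby \cite{GK} constructed such \dfn{broken} achiral fibrations on all closed oriented 4-manifolds, and the negative critical points were then removed in \cite{AK, Baykur, Lekili}. Without folds there is an obstruction: Gompf and Stipsicz \cite[Theorem~8.4.13]{GS} showed that a definite manifold with an achiral fibration or pencil satisfies $1-b_1+b_2\geq 0$. As far as we know, the existence problem has remained open even for simply connected indefinite manifolds ({\em cf.} \cite{Yakupov}).

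We solve this problem for all fundamental groups. Throughout, $X$ is a smooth, closed, connected, oriented 4-manifold, and it is \dfn{indefinite} if $b_2^+$ and $b_2^-$ are both positive. For $n\geq 1$ let $S_n$ be the spun lens space, obtained from $S^1\times L(n,1)$ by surgery on $S^1\times\{pt\}$. Here $L(1,1)=S^3$, so $S_1=S^4$.

\begin{Thm}\label{main}
The manifold $X$ admits an achiral Lefschetz fibration over $S^2$ if and only if either
\begin{enumerate}
\item $X$ is indefinite, or
\item $X$ is diffeomorphic to $M\#k\CP^2$ or $M\#k\CPb$, where $k\geq 0$ and $M$ is $S^1\times L(n,1)$ or $S_n$ for some $n\geq 1$.
\end{enumerate}
\end{Thm}

The list in (2) comes from fibrations by tori, which are well understood through the work of Matsumoto \cite{Matsumoto82, Matsumoto85}. The substance of the theorem is existence in case (1), which we prove in a more precise form.

\begin{Thm}\label{class}
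Let $A\in H_2(X;\Z)$ be a class of infinite order with $A\cdot A=0$. For all sufficiently large $m$ there is an achiral Lefschetz fibration $X\to S^2$ whose fiber represents $2^mA$.
\end{Thm}

We do not know when $A$ itself is a fiber class. Unlike the fibrations in \cite{EF}, ours have no sections. In general this cannot be helped, since the theorem applies to aspherical manifolds such as $T^4$. Two immediate consequences of Theorem~\ref{main} are as follows.

\begin{Cor}
For every $X$, both $X\#S^2\times S^2$ and $X\#S^2\widetilde\times S^2$ admit achiral Lefschetz fibrations over $S^2$. A simply connected $X$ admits one if and only if it is indefinite or diffeomorphic to $S^4$, $\#k\CP^2$ or $\#k\CPb$.
\end{Cor}

Our methods also show how little achirality is needed once base points are allowed. By an \dfn{achiral Lefschetz pencil} we mean one that has at least one base point, with all base points positively oriented. Those without negative critical points are covered by the theorems of Donaldson and Gompf, and the next result covers all the others.

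\begin{Thm}\label{pencil}
Let $q\geq 1$. Then $X$ admits an achiral Lefschetz pencil with exactly $q$ negative critical points if and only if there are an integral lift $K$ of $w_2(X)$ and a closed, connected, oriented, embedded surface $\Sigma\subset X$ with
\[
K^2=2\chi(X)+3\sigma(X)-4q,\qquad \Sigma\cdot\Sigma>0,\qquad 2g(\Sigma)-2<\Sigma\cdot\Sigma+K\cdot\Sigma.
\]
\end{Thm}

\begin{Cor}\label{two}
Let $X$ be indefinite with $b_2\geq 3$, and let $q\geq 1$. Then $X$ admits an achiral Lefschetz pencil with exactly $q$ negative critical points if and only if $q\equiv 1-b_1+b_2^+\pmod 2$. So if $X$ is not symplectic, the least number of negative critical points in a pencil is one when $b_1+b_2^+$ is even and two when it is odd.
\end{Cor}

As in \cite{EF} we split $X$ into two pieces and use contact topology to match the open books on their boundaries. As in \cite{GK} one of the pieces is concave. The difficulty is to stabilize the concave piece and to add 1-handles to it, which Gay and Kirby do by introducing folds. We use instead a relative version of the degree doubling of pencils studied by Smith \cite{Smith} and Auroux and Katzarkov \cite{AuK}. It creates base points and prescribed vanishing cycles without changing the boundary. The vanishing cycles supply positive stabilizations, and pairs of oppositely oriented base points supply 1-handles. The idea of summing oppositely oriented pencils at their base points is due to Gompf \cite{Gompf}, who used it to construct achiral fibrations without sections.

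\section{Open books, handles and caps}\label{sec:caps}
Each critical point of an \dfn{achiral Lefschetz fibration} is modeled on $(z_1,z_2)\mapsto z_1z_2$. It is \dfn{positive} or \dfn{negative} according to whether the chart preserves or reverses orientation. As in \cite{EF, GS}, vanishing cycles may be inessential. We separate critical values by a small perturbation whenever necessary. Blowing down a section of square $-1$ or $+1$ creates a \dfn{positive} or \dfn{negative base point}, modeled on $(z_1,z_2)\mapsto[z_1:z_2]$. Fibers are oriented as preimages and include the base points. A \dfn{2-handlebody} is built from one 0-handle and handles of index one and two.

We regard an \dfn{open book} on a closed 3-manifold as a map to $D^2$ which is the projection on a neighborhood $B\times D^2$ of the binding and is a bundle over $\bdy D^2$ elsewhere. The fiber $P$ of this bundle is the \dfn{page}. An achiral Lefschetz fibration $W\to D^2$ whose fibers have boundary restricts to an open book on $\bdy W$, and we say it \dfn{fills} this open book.

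Two kinds of handles can be attached compatibly with an open book. A \dfn{binding handle} is an oriented 1-handle $[0,1]\times I\times D^2$ attached along two balls $I\times D^2\subset B\times D^2$, respecting the $D^2$ coordinate. It adds a band to the page and extends the monodromy by the identity. Sliding one of its feet along the binding does not change the resulting manifold with open book, up to diffeomorphism. A positive (negative) \dfn{Lefschetz handle} is a 2-handle attached along a curve in a page with framing $-1$ ($+1$) relative to the page. It corresponds to a fibration over an annulus with one critical point, so turned upside down it is again a Lefschetz handle. A fibration $W\to D^2$ extends over handles of both kinds.

A binding handle is canceled by a Lefschetz handle whose attaching curve runs once over the new band and meets the old page in an arc $\alpha$. The pair forms a product cobordism, and the open book at its far end is the positive or negative \dfn{stabilization} along $\alpha$. In particular, if $W$ fills an open book then it fills every stabilization of it. See \cite{Etnyre, GK, GS} for these facts.

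Our concave pieces are a special case of those in \cite{GK}. Write $S^2$ as a union of two disks $D\cup D'$. Let $Z\to D'$ be an achiral Lefschetz fibration with closed connected fiber $F=P\cup Q$, where the subsurfaces $P$ and $Q$ meet along their common nonempty boundary. Suppose $Q$ extends to a trivial subbundle $Q\times\bdy D\subset \bdy Z$. Form $Z\cup(Q\times D)\to S^2$, and blow down some disjoint interior sections of square $\pm1$, possibly none. We may take these sections to be constant over $D$. The result $C$, with its map to $S^2$, is a \dfn{cap}. Its boundary has an open book with page $P$. When we speak of contact structures or signs of stabilizations on this boundary, we orient it as $-\bdy C$. If $X=C\cup W$ and $W$ fills the open book of $C$, up to isotopy, then the two maps fit together. They give an achiral Lefschetz fibration of $X$ if $C$ has no base points, and a pencil if $C$ has base points and these are positive.

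Attaching a Lefschetz handle to a cap gives a cap, with a smaller disk $D$ and the same $Q$. We can also \dfn{cut} a cap along a properly embedded arc $a\subset Q$ that misses the base points, by deleting $\nu(a)\times D$, where $\nu(a)$ is a band around $a$. This moves the band from $Q$ to $P$. The deleted piece is a binding handle attached to $-\bdy C$.

The \dfn{standard cap} $N(F,n)$ has no critical points, and its $Q$ consists of $n$ disks, each containing one positive base point. Explicitly, we attach $(-1)$-framed 2-handles to $F\times D'$ along $n$ circles $\{p_i\}\times\bdy D'$ and blow down the resulting spheres. Thus $N(F,n)$ is the disk bundle over $F$ with Euler number $n$. An orientation preserving diffeomorphism of $F$ permuting the $n$ parameterized disks induces a fiber preserving automorphism of $N(F,n)$. If a cap has $n\geq1$ base points, all positive, then each closed regular fiber has a standard cap as a neighborhood. Indeed, in the blow-up one takes the preimage of a small disk together with fibered neighborhoods of the $n$ sections.

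\section{Contact structures and fillings of open books}
Each open book on a closed, connected, oriented 3-manifold supports a contact structure, unique up to isotopy. A binding handle changes it by contact connected sum, and a negative stabilization makes it overtwisted; see \cite{Etnyre}. We need the following four results.

\begin{Thm}[Giroux 2002, \cite{Giroux}; see also \cite{BHH}]\label{giroux}
Two open books support isotopic contact structures if and only if they become isotopic after positive stabilizations.
\end{Thm}

\begin{Thm}[see \cite{Etnyre}]\label{page}
Let $L$ be a Legendrian link in $(Y,\xi)$. Any open book supporting $\xi$ can be positively stabilized and isotoped so that $L$ lies in a page and its contact and page framings agree. The result of contact $(\pm1)$-surgery on $L$ is then supported by the open book obtained by $(\pm1)$-surgery relative to the page.
\end{Thm}

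\begin{Thm}[Eliashberg 1989, \cite{Eliashberg}]\label{ot}
Overtwisted contact structures on a closed connected 3-manifold are isotopic whenever their plane fields are homotopic.
\end{Thm}

\begin{Thm}[Cieliebak and Eliashberg 2012, {\cite[Theorem~13.1]{CE}}]\label{ce}
Let $V$ be a 4-dimensional cobordism built from 1- and 2-handles. Let $J$ be an almost complex structure on $V$ whose complex tangencies along $\bdy_-V$ form a positive overtwisted contact structure. Then $J$ is homotopic, relative to $\bdy_-V$, to the almost complex structure of a Weinstein cobordism in which the 2-handles are attached along Legendrian links with overtwisted complements.
\end{Thm}

We keep track of plane fields using spinors. Up to homotopy, an almost complex structure on an oriented 4-manifold is a spin$^c$ structure with a nowhere zero section of its positive spinor bundle $S^+$. Along the boundary it is equivalent to its plane field of complex tangencies. On a closed manifold the Euler number of $S^+$ is
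\begin{equation}\label{euler}
\tfrac14\left(c_1^2-2\chi-3\sigma\right).
\end{equation}

An achiral fibration, pencil or cap $f$ determines an almost complex structure $\ker df\oplus f^*TS^2$ away from its critical and base points. Up to homotopy, its plane field on the boundary is the contact structure supported by the open book. The spin$^c$ structure extends over all the missing points. The section of $S^+$ extends without zeros over the positive ones, and has a zero of index $-1$ at each negative critical point; see \cite[Section~8.4]{GS}. If $F$ is a closed regular fiber with $n_+$ positive and $n_-$ negative base points, then $F\cdot F=n_+-n_-$ and
\begin{equation}\label{adj}
c_1\cdot F=\chi(F)+n_+-3n_-.
\end{equation}
Indeed, $\ker df$ is trivialized near a base point by the radial vector field, so it contributes $\chi(F)-n_+-n_-$, while $f^*TS^2$ contributes $2F\cdot F$.

The next proposition is a relative form of the matching argument in \cite{EF}, with a count of the negative critical points.

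\begin{Prop}\label{fill}
Let $W$ be a 2-handlebody with a spin$^c$ structure. Let $\psi$ be a section of $S^+$ that is nonzero along $\bdy W$ and has algebraically $-q$ zeros. Suppose an open book on $\bdy W$ supports a contact structure $\xi$ homotopic to the plane field of $\psi$.
\begin{enumerate}
\item If $q\geq1$ and $\xi$ is overtwisted, then after positive stabilizations the open book is filled by an achiral Lefschetz fibration on $W$ with exactly $q$ negative critical points.
\item In any case, after positive and negative stabilizations it is filled by an achiral Lefschetz fibration on $W$.
\end{enumerate}
\end{Prop}

\begin{proof}
For (1), give the 0-handle $B^4$ the fibration obtained from $D^2\times D^2$ by $q$ negative stabilizations. Its boundary is overtwisted, and it determines a section $\psi'$ of $S^+|_{B^4}$ with algebraically $-q$ zeros. Since $S^3$ is 2-connected, $\psi'$ extends over the 1- and 2-handles without further zeros. Apply Theorem~\ref{ce} to the resulting almost complex structure on $W\setminus \Int B^4$. We obtain a Weinstein cobordism whose positive boundary $\xi'$ is overtwisted and homotopic to the plane field of $\psi'$.

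Extend the fibration over the Weinstein handles one at a time. A 1-handle is attached as a binding handle. By Theorem~\ref{page}, a 2-handle is a positive Lefschetz handle after some positive stabilizations. This gives a fibration on $W$ with exactly $q$ negative critical points, whose open book supports $\xi'$.

Nowhere zero sections of $S^+$ over the connected 3-manifold $\bdy W$ are classified up to homotopy by the algebraic number of zeros of an extension to $W$. Hence $\xi$ and $\xi'$ are homotopic, and so they are isotopic by Theorem~\ref{ot}. Theorem~\ref{giroux} finishes the proof of (1).

A negative stabilization adds to $W$ a collar with one negative critical point. So it increases $q$ by one, and it makes $\xi$ overtwisted. Thus (2) follows from (1).
\end{proof}

\section{Doubling and summing caps}
Call a cap \dfn{positive} if all its critical and base points are positive, it has at least two base points, and $Q$ is connected. A \dfn{negative} cap is a positive cap with its orientation reversed.

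\begin{Lem}\label{double}
Let $n\geq2$. The manifold $N=N(F,n)$ has a positive cap structure which has the same disk $D$ as the standard one and agrees with it near $\bdy N$. It has $4n$ base points, and its fiber $F'=P\cup Q'$ satisfies
\[
[F']=2[F],\qquad \chi(F')=2\chi(F)-2n.
\]
Moreover, let $\alpha$ be a properly embedded arc joining two different boundary components of the page $P$ over a point $t\in\bdy D$. We can arrange that some embedded path in $D'$ from $t$ to a critical value has a vanishing cycle $v$ with $v\cap P=\alpha$, and that its vanishing disk misses the base points.
\end{Lem}

\begin{proof}
We obtain both structures by pulling back pencils on $\CP^2$. Let $o$ be the origin of $\C^2\subset\CP^2$. The map $\lambda=x/y$ makes $\CP^2\setminus\{o\}$ a line bundle of degree one over $\CP^1$. Choose a simple branched covering $F\to\CP^1$ of degree $n$. After composing with a diffeomorphism of $\CP^1$, we may assume that the branch values are real numbers
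\[
\lambda_1=1,\qquad \lambda_2,\dots,\lambda_b<-1.
\]
Give $F$ the induced complex structure, and let $E$ be the pulled back line bundle. Then $\Pi\colon E\to\CP^2\setminus\{o\}$ is an $n$-fold covering, simply branched along the lines $\ell_j=\{x=\lambda_jy\}$.

For $r>0$ put $U=\{|x|\leq r,\ |y|\leq 2r\}$ and $N=\Pi^{-1}(\CP^2\setminus\Int U)$. The lines $x=t$ with $0<|t|\leq\infty$ are transverse to the $\ell_j$, and those with $|t|\leq r$ meet the $\ell_j$ only where $|y|\leq r$. So $x\circ\Pi$ is the standard cap structure on $N$, with $D=\{|t|\leq r\}$. The page over $t\in\bdy D$ is the preimage of the disk $\{x=t,\ |y|\leq 2r\}$, and $\Pi$ is a trivial covering over the boundary of this disk.

For small $\epsilon>0$ consider the pencil of conics
\[
h=\frac{x+y^2}{1-\epsilon x^2}.
\]
It has four transverse base points, at which $|\lambda|=\epsilon^{-1/4}$. It has three nondegenerate critical points, which lie on the lines $x=0$ and $y=0$. None of these seven points is on any $\ell_j$. Each $h|_{\ell_j}$ is therefore a rational function of degree two, and has two nondegenerate critical points. Zero is a regular value of $h$ and of every $h|_{\ell_j}$.

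Let $\beta$ be a radial cutoff function which is $0$ within distance $\delta/2$ of $o$, is $1$ beyond distance $\delta$, and has $|d\beta|=O(1/\delta)$. Set $g=x+\beta(h-x)$ on the $\delta$-ball and $g=h$ elsewhere. As $h-x$ vanishes to second order at $o$, we have $dg=dx+O(\delta)$ on the ball. So for small $\delta$ neither $g$ nor any $g|_{\ell_j}$ has critical points there. Finally, choose $r$ so small that $g=x$ near $U$ and $D$ contains no critical value of $g$ or of any $g|_{\ell_j}$.

Near a ramification point $\Pi$ has the form $(w,z)\mapsto(w^2,z)$. Hence the critical points of $g\circ\Pi$ are the preimages of those of $h$, together with the ramification points over the critical points of the $h|_{\ell_j}$. They are all holomorphic and nondegenerate. Thus $g\circ\Pi$ is a cap structure on $N$ with only positive critical points and $4n$ positive base points. It equals $x\circ\Pi$ near $\bdy N$. A generic closed fiber far from $D$ is the preimage of a conic, so $[F']=2[F]$.

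The surface $Q'$ is the preimage of $g^{-1}(0)\setminus\Int U$. Inside the $\delta$-ball this set is an annulus missing the $\ell_j$. Outside the ball it is the conic $x=-y^2$, which $\lambda$ maps isomorphically to $\CP^1$. So $Q'$ is a copy of $F$ with $n$ disks removed. In particular it is connected, and $\chi(F')=2\chi(F)-2n$.

It remains to find $v$. On a fixed large ball $g$ is $C^1$-close to $x+y^2$, so there $y$ is a coordinate on each fiber. For $x+y^2$ itself, the fiber over $t$ meets $\ell_j$ at the roots of $y^2+\lambda_jy=t$. Let $-\frac14\leq t<0$. For $j\geq2$ the two roots are positive and distinct. For $j=1$ they are negative, and they coincide exactly when $t=-\frac14$. Since $g$ vanishes at $o$ and commutes with complex conjugation, the same holds for $g$, with $-\frac14$ replaced by a nearby real critical value $t_1$ of $h|_{\ell_1}$. Thus along the path $[t_1,-r]$ the real segment joining the two points of $\ell_1$ meets no other branch point, and it shrinks to a point at $t_1$. The vanishing cycle $v$ is the circle that double covers this segment. The vanishing disk stays far from the base points.

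Over $t=-r$ the segment runs from $y=-r$ to a point near $y=-1$, so it crosses the circle $|y|=2r$ once. Hence $v\cap P$ is a single arc. Its ends are distinct preimages of $y=-2r$, so they lie on different components of $\bdy P$. Up to isotopy, any two such arcs differ by an orientation preserving diffeomorphism of $F$ permuting the $n$ disks. Transporting $g\circ\Pi$ by the corresponding automorphism of the standard cap, and prolonging the path alongside $\bdy D$, we obtain any prescribed $\alpha$.
\end{proof}

To \dfn{double} a positive cap $C$, apply Lemma~\ref{double} to a standard neighborhood of a closed regular fiber. This changes neither the manifold $C$ nor the open book on $\bdy C$. In $Q$ it replaces the disks around the base points by the connected surface $Q'$, so the new cap is positive. The number of base points is multiplied by four. Both $[F]$ and $\chi(F)+F\cdot F$ are multiplied by two. Negative caps are doubled in the same way.

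We now exchange base points for 1-handles.

\begin{Lem}\label{sum}
Let $C_+$ be a positive cap and $C_-$ a negative cap, each with $k$ base points. Let $C$ be obtained from $C_+\sqcup C_-$ by attaching any $k$ binding handles, each with one foot on $C_+$ and one on $C_-$. Then $C$ has a cap structure without base points that induces the resulting open book on $\bdy C$. Its fiber represents $[F_+]+[F_-]$.
\end{Lem}

\begin{proof}
Identify the two base spheres so that the disks $D$ agree. Let $I_i^\pm\times D$ be the feet of the $i$th handle, where $I_i^\pm\subset\bdy Q_\pm$. Choose standard balls $V_i^\pm$ about the base points, corresponding over $D$ to small disks $\Delta_i^\pm\subset Q_\pm$. Since $Q_\pm$ is connected, there are disjoint arcs $a_i^\pm$ in the complement of these disks, with $a_i^\pm$ running from the midpoint of $I_i^\pm$ to $\bdy\Delta_i^\pm$.

On each $\bdy V_i^\pm$ the map to $S^2$ is the Hopf fibration. Following \cite{Gompf}, remove the balls and glue $\bdy V_i^+$ to $\bdy V_i^-$ by a bundle map covering the identity. The orientations match because the base points have opposite signs. We may take the gluing to be constant over $D$ and to join $a_i^+$ and $a_i^-$ into an arc $a_i$. The result is a cap with no base points and with page $P_+\sqcup P_-$. Cut it along all the $a_i$ to obtain a cap $C'$. The boundary of $C'$ consists of $\bdy C_+\sqcup\bdy C_-$ with the feet removed, together with cylinders $a_i\times\bdy(I\times D)$ that map to $D$ by projection. This is exactly $\bdy C$ with its open book.

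We claim that this identification extends to a diffeomorphism $C'\to C$. The set $V_i^\pm\cup(\nu(a_i^\pm)\times D)$ is a ball joined to $\bdy C_\pm$ by a thickened arc, so it is a collar on the foot $I_i^\pm\times D$. Deleting these sets leaves a copy of $C_\pm$. In its boundary each foot has been replaced by the cylinder $a_i^\pm\times\bdy(I\times D)$, closed off by a 3-ball in $\bdy V_i^\pm$. We obtain $C'$ by gluing these 3-balls in pairs. Splitting $C$ along the cocores of its 1-handles gives the same description. The two gluing maps agree on the boundaries of the 3-balls, so they are isotopic relative to the boundary by \cite{Cerf}. This proves the claim. The closed fiber is $F_+\sqcup F_-$ tubed together at the base points, and so it represents $[F_+]+[F_-]$.
\end{proof}

\section{Proof of Theorem~\ref{main}}
We first construct the fibrations on indefinite manifolds.

\begin{proof}[Proof of Theorem~\ref{class}]
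Choose a class $G$ with $A\cdot G>0$ and put $A'=2(A\cdot G)G-(G\cdot G)A$. Then $A'\cdot A'=0$ and $A\cdot A'>0$. The classes $A\pm A'$ are orthogonal and have squares $\pm n$, where $n=2A\cdot A'\geq2$. Represent them by connected embedded surfaces $\Sigma_\pm$. Their intersection points cancel algebraically, so we can make them disjoint by tubing one along arcs in the other.

Since $A'\cdot\Sigma_\pm>0$, twisting any spin$^c$ structure by a large negative multiple of the dual of $A'$ gives a structure $\s$ with
\[
c_1(\s)\cdot\Sigma_+\leq\chi(\Sigma_+)+n,\qquad c_1(\s)\cdot\Sigma_-\leq\chi(\Sigma_-)-3n.
\]
In each inequality the two sides have the same parity. Add trivial handles to the surfaces until both are equalities. Let $C_\pm$ be disjoint tubular neighborhoods of $\Sigma_\pm$. Give $C_+$ the standard cap structure and $C_-$ the mirror image of one, with oriented fibers $\Sigma_\pm$. By Equation~\eqref{adj}, and because $H^2(C_\pm;\Z)=\Z$, these caps induce the spin$^c$ structures $\s|_{C_\pm}$.

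Choose a handle decomposition of $X$ relative to $C_+\sqcup C_-$ with no 0-handles and one 4-handle. Isotope the 1-handles to be binding handles, and let $C_1$ be their union with $C_+\sqcup C_-$. The rest of $X$, turned upside down, is a 2-handlebody $W_1$, and $Y=\bdy W_1=-\bdy C_1$ has an open book. Let $Y_0\subset Y$ be $\bdy C_+\sqcup\bdy C_-$ with the feet removed. The spin$^c$ structure of the supported contact structure agrees with $\s$ on $Y_0$. The rest of $Y$ consists of copies of $S^2\times I$, so $H^2(Y,Y_0;\Z)=0$ and the two structures agree on $Y$. The contact structure is therefore the plane field of a section of $S^+$ over $W_1$ that is nonzero along $Y$. By Proposition~\ref{fill}(2), $W_1$ fills the open book after a sequence of stabilizations. Stabilizing further, we may assume that the binding is connected.

These stabilizations form a product cobordism, which we insert as a collar between $C_1$ and $W_1$. Seen from $C_1$ it consists of binding handles and Lefschetz handles. The latter miss the binding, so all the binding handles can be attached first. Add the binding handles to $C_1$, and add the Lefschetz handles, upside down, to $W_1$. We obtain a splitting
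\[
X=C\cup W
\]
in which $C$ is $C_+\sqcup C_-$ with binding handles attached, and $W$ has an achiral Lefschetz fibration filling the open book on $\bdy C$.

Next we arrange that each binding handle joins $C_+$ to $C_-$. First slide all the feet onto $\bdy P_+\sqcup\bdy P_-$. Suppose some band has both feet on $\bdy P_+$. The binding is connected, so the page without this band has exactly two boundary components, with one foot on each. At least one of these components contains an arc of $\bdy P_-$, and we slide the foot on that component into this arc. Bands with both feet on $\bdy P_-$ are treated in the same way.

We can also increase the number of handles by one, keeping all these properties. To do so, stabilize along an arc from $\bdy P_+$ to $\bdy P_-$, and as before give the binding handle to $C$ and the Lefschetz handle to $W$. Thus for any sufficiently large $j$ we may assume that there are exactly $4^jn$ handles, each joining $C_+$ to $C_-$.

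Now double $C_+$ and $C_-$ each $j$ times. Their open books do not change, and they become a positive and a negative cap with $4^jn$ base points each. By Lemma~\ref{sum}, $C$ is a cap without base points whose open book is filled by $W$. This gives an achiral Lefschetz fibration of $X$ with fiber class $2^j([\Sigma_+]+[\Sigma_-])=2^{j+1}A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
An indefinite unimodular form has a nonzero isotropic vector, so Theorem~\ref{class} gives a fibration in case (1). For completeness we include the analysis of the remaining case ({\em cf.} \cite{Matsumoto82, Matsumoto85} and \cite[Section~8.4]{GS}).

Suppose $X$ is not indefinite and has an achiral Lefschetz fibration over $S^2$. The fiber $F$ is connected because the base is simply connected. Since $F\cdot F=0$, its class is torsion, and so $F$ is a torus by Equation~\eqref{adj}. Each inessential vanishing cycle gives a sphere of square $\pm1$ in a fiber, and these squares all have the same sign. Blowing down, we write $X$ as $M\#k\CP^2$ or $M\#k\CPb$, where $M$ is fibered with only essential vanishing cycles and is not indefinite. If there are no vanishing cycles, then $M$ is a torus bundle over $S^2$ other than the product. Since $\mathrm{Diff}_0(T^2)$ retracts onto the translations, $M=S^1\times L(n,1)$ with $n\geq1$.

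Otherwise let $Z$ be the complement in $M$ of a neighborhood of $F$. As $[F]$ is torsion, the meridian of $F$ has infinite order in $H_1(Z)$. This group is the quotient of $H_1(F)$ by the vanishing cycles. Hence they are all parallel to one curve $v$, and $H_1(M)$ is finite. The total monodromy is trivial, so there are equally many critical points of each sign. If there were two of each, their vanishing disks would form spheres of squares $-2$ and $2$. So there is one of each.

Rotation of the fibers along $v$ defines a circle action on $Z$, modeled on $(e^{i\theta}z_1,e^{-i\theta}z_2)$ at the two critical points and free elsewhere. It extends over $M$, because $F\times D^2$ is glued in by a loop of translations. The orbit space $L$ is a circle bundle over $S^2$. The Euler class of the free part of the action is dual to an embedded arc in $L$ joining the two fixed points. So the action is a product outside a ball around this arc. Over the ball it agrees with the suspended Hopf action on $S^4$, with a neighborhood of a free orbit removed. Thus $M$ is obtained from $S^1\times L$ by surgery on $S^1\times\{pt\}$. Since $H_1(M)$ is finite, $L=L(n,1)$ with $n\geq1$. The framing of the surgery is immaterial, since a circle action on $L$ with a fixed circle gives a diffeomorphism of $S^1\times L$ exchanging the two framings. Hence $M=S_n$.

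Conversely, $S^1\times L(n,1)$ and $S_n$ carry the circle actions just described. Composing the orbit map with $L(n,1)\to S^2$ gives an achiral Lefschetz fibration. Blowing up regular points, with either orientation, gives the rest of the list.
\end{proof}

\section{Pencils with few negative critical points}
To control the number of negative critical points we use a single positive cap. The prescribed vanishing cycle in Lemma~\ref{double} allows us to stabilize it.

\begin{Lem}\label{stab}
Let $C$ be a positive cap. Any positive stabilization of its open book is induced, up to isotopy, by another positive cap structure on $C$. In passing to this structure, $[F]$ and $\chi(F)+F\cdot F$ are multiplied by two.
\end{Lem}

\begin{proof}
Let $\alpha$ be the stabilizing arc, in the page over $t\in\bdy D$. Let $N\subset C$ be a standard neighborhood of a closed regular fiber. The boundary of $N$ maps onto a disk $D_1\supset D$, and $N$ meets $Q$ in small disks about the base points. Since $Q$ is connected, we can extend $\alpha$ by two disjoint arcs in $Q\setminus\Int N$ to an arc $\alpha'$ joining two different such disks. Choose an embedded path of regular values in $D_1\setminus\Int D$ from $t$ to $\bdy D_1$, and transport $\alpha'$ along it to a page of $N$. Double $C$, prescribing this arc in Lemma~\ref{double}.

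The doubled cap has a path $\gamma$ from $t$ to a critical value whose vanishing cycle $v$ meets $P$ in $\alpha$. The rest of $v$ is a single arc $a$ in the new $Q$, missing the base points. Let $Q^*$ be the new $Q$ cut along $a$. The arc $a$ consists of our two extending arcs and an arc in $Q'$. Cutting along these in turn, we always cut a connected piece along an arc joining two different boundary components. So $Q^*$ is connected.

Let $D^*$ be the union of $D$ and a thin neighborhood of $\gamma$. Since $v$ misses $Q^*$, the product $Q^*\times D$ extends to a product $Q^*\times D^*$ containing the exceptional sections over $D^*$. Together with the preimage of $S^2\setminus\Int D^*$, it forms a positive cap $C^*\subset C$. The region between $\bdy C$ and $\bdy C^*$ is built on $-\bdy C$ from the binding handle $\nu(a)\times D$ and a positive Lefschetz handle along $v$. This is the product cobordism of the positive stabilization along $\alpha$. Absorbing this collar identifies $C^*$ with $C$.
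\end{proof}

\begin{proof}[Proof of Theorem~\ref{pencil}]
Given an integral lift $K$ of $w_2(X)$ and an embedded surface $\Sigma$, define the integer
\[
e(\Sigma)=\tfrac12\bigl(\chi(\Sigma)+\Sigma\cdot\Sigma+K\cdot\Sigma\bigr).
\]
For connected $\Sigma$, the last inequality in the theorem says that $e(\Sigma)>0$.

Suppose first that $X$ has a pencil with $q\geq1$ negative critical points, $n$ base points and fiber $F$. Put $K=-c_1$. Then $K^2$ has the stated value by \eqref{euler}, and $e(F)=0$ by \eqref{adj}. Take a fiber $F_0$ whose one critical point is negative, and two regular fibers $F_1$ and $F_2$. After a perturbation near the base points, their union is an immersed surface with $3n$ positive double points and one negative double point. Its domain has Euler characteristic $3\chi(F)+2$. One branch of $F_0$ at the negative double point lies on a component that meets both $F_1$ and $F_2$. Choose an arc in this component from the negative double point to a point of $F_0\cap F_1$, avoiding all other double points. Tube the other branch to $F_1$ along this arc. This removes two double points, and it respects orientations because their signs are opposite. Resolving the remaining $3n-1$ double points gives a connected embedded surface $\Sigma$ with
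\[
[\Sigma]=3[F],\qquad \chi(\Sigma)=3\chi(F)-6n+2.
\]
Hence $\Sigma\cdot\Sigma=9n>0$ and $e(\Sigma)=3e(F)+1=1$.

Conversely, suppose $K$ and $\Sigma$ are given. We begin by making $e(\Sigma)$ large. Resolving the union of $\Sigma$ and a push-off that meets it positively doubles $e$, so we may assume $\Sigma\cdot\Sigma\geq2$. Fix a handle decomposition of $X$ relative to a tubular neighborhood $N$ of $\Sigma$, with no 0-handles, one 4-handle and, say, $s$ 1-handles. Let $F'\subset N$ be a closed regular fiber from Lemma~\ref{double}, so that $e(F')=2e(\Sigma)$. We can build $N$ from a standard neighborhood of $F'$ by attaching Lefschetz handles and then the rest of $Q'\times D$. The connected surface $Q'$ is obtained from the disks about the base points by adding bands, and the product of each band with $D$ is attached as a 3-handle. So $X$ also has a decomposition with just $s$ 1-handles relative to a neighborhood of $F'$. Replacing $\Sigma$ by $F'$ repeatedly, we may assume that $e=e(\Sigma)\geq s$. Put $n=\Sigma\cdot\Sigma$. After adding canceling pairs of 1- and 2-handles we have
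\[
X=C\cup W,\qquad C=N(\Sigma,n)\,\natural\, e(S^1\times B^3),
\]
where $W$ is a 2-handlebody.

Next we make $C$ into a positive cap with overtwisted boundary. Let $\widehat\Sigma=\Sigma\#eT^2$. Give $\widehat N=N(\widehat\Sigma,n)$ the positive cap structure of Lemma~\ref{double}, which has the standard open book. On a page choose disjoint nonseparating curves $L_1,\dots,L_e$, one in each new torus summand. Attaching 2-handles to $\widehat N$ along the $L_i$ with the page framing gives $C$, with $[\widehat\Sigma]$ corresponding to $[\Sigma]$. To see this, let $\widehat\Sigma_0$ and $\Sigma_0$ be the complements of a disk containing the points $p_i$. Then $\widehat N$ is $\widehat\Sigma_0\times I\times I$ with an $n$-framed 2-handle along $\bdy\widehat\Sigma_0$. Attaching 3-dimensional 2-handles along the $L_i$ turns $\widehat\Sigma_0\times I$ into $\Sigma_0\times I$ with $e$ 1-handles, relative to $\bdy\Sigma_0\times I$.

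By Legendrian realization (see \cite{Etnyre}) we may take the $L_i$ to be Legendrian in $-\bdy\widehat N$, with contact framing equal to the page framing. Let $L_i'$ be a Legendrian stabilization of $L_i$ inside a standard neighborhood of $L_i$. By Theorem~\ref{page} and Lemma~\ref{stab}, $\widehat N$ has a positive cap structure in which the $L_i'$ lie on a page with their contact framings. Attach positive Lefschetz handles to this cap along the $L_i'$. In $-\bdy\widehat N$ this is contact $(+1)$-surgery, and its framing is the contact framing of $L_i$. So we obtain a positive cap structure on $C$. A Legendrian divide on the boundary of the standard neighborhood of $L_1$ has the surgery slope. It therefore bounds an overtwisted meridian disk after the surgery ({\em cf.} \cite{DGS}).

At each doubling both $[F]$ and $\chi(F)+F\cdot F$ were multiplied by two. So by Equation~\eqref{adj} the almost complex structure of this cap satisfies
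\[
c_1\cdot\Sigma=\chi(\widehat\Sigma)+n=\chi(\Sigma)-2e+n=-K\cdot\Sigma.
\]
Choose a spin$^c$ structure on $X$ with $c_1=-K$. Since $H^2(C;\Z)=\Z$, the almost complex structure on $C$ is given by a nowhere zero section of $S^+|_C$. By \eqref{euler}, an extension of this section over $W$ has algebraically $-q$ zeros. By Proposition~\ref{fill}(1), after positive stabilizations the open book of $C$ is filled by a fibration on $W$ with exactly $q$ negative critical points. By Lemma~\ref{stab}, the stabilized open book is induced by a positive cap structure on $C$. Gluing the two gives the required pencil.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{two}]
A characteristic class satisfies $K^2\equiv\sigma\pmod 8$, and
\[
(2\chi+3\sigma-4q)-\sigma=4(1-b_1+b_2^+-q).
\]
So the parity condition is necessary. Assume that it holds. By the classification of indefinite forms, the intersection form is the sum of a hyperbolic pair, with standard basis $u,u'$, and a unimodular form of positive rank. For each characteristic vector $w$ of the second summand there is an integer $j$ such that $K=2u+2ju'+w$ has square $8j+w^2=2\chi+3\sigma-4q$. Thus there are infinitely many integral lifts $K$ of $w_2(X)$ with this square, distinct modulo torsion.

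Fix finitely many connected surfaces of positive square that span $H_2(X;\Q)$. For one of them, say $\Sigma$, the numbers $|K\cdot\Sigma|$ are unbounded. So for a suitable $K$ and a suitable orientation of $\Sigma$ we have $2g(\Sigma)-2<\Sigma\cdot\Sigma+K\cdot\Sigma$, and Theorem~\ref{pencil} applies.
\end{proof}

\end{document}
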